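# Exact Sampling of Directed Spanning Trees in Nearly Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

Gibbs samplers for models with a tree component need draws of a directed spanning tree with probability proportional to the product of its edge weights. We give an algorithm that produces an exact draw, for any directed graph with $m$ edges and arbitrary positive weights, in an expected $O(m\log^C m)$ arithmetic operations, where $C$ is an absolute constant. The bound does not depend on the weights, the cover time or any spectral quantity, and it is optimal up to the logarithmic factor. Nearly linear time was previously known only for approximate sampling, on undirected graphs and on unweighted Eulerian graphs. The main idea is that certain determinantal distributions can be sampled by solving a piecewise linear equation with a uniformly random right-hand side. As a consequence, an exact draw from the invariant distribution of any finite irreducible Markov chain also takes nearly linear time.

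**Keywords:** Arborescence; Bottleneck; Determinantal distribution; Exact sampling; Laplacian solver; Matrix-tree theorem.

## 1. Introduction

Trees describe ancestry in dendrograms, dependence in graphical models and contiguity in spatial partitions. In many Bayesian models of this kind the likelihood factorizes over the edges. The full conditional distribution of a spanning tree $\vec T$, with edges pointing away from its root $r$, then has the form

$$
\Pr(\vec T,r)\propto g_r\prod_{(j\to l)\in \vec T}q_{j,l}. \tag{1}
$$

The weights $q_{j,l}$ are kernel values. They need not be symmetric and may differ by many orders of magnitude. Throughout, $n$ counts nodes and $m$ counts edges.

The classical samplers follow a random walk (Broder, 1989; Aldous, 1990; Wilson, 1996), and their cost is governed by cover or hitting times. Tam, Dunson & Duan (2024) quantified how bottlenecks inflate the cover time. They proposed an exact fast-forwarded algorithm that jumps to the next unvisited node and finishes in $O(n)$ iterations. However, up to $n-1$ of these iterations solve a linear system on the visited nodes. This takes $O(n^4)$ operations with direct solves, and the cost of iterative solves depends on conditioning. To our knowledge, the best worst-case bound for general directed graphs is the $O(n^\omega)$ of Colbourn, Myrvold & Neufeld (1996). Here $\omega\ge2$ is the matrix multiplication exponent, for which the bound $9/4$ was recently announced (OpenAI, 2026).

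More is known for special graphs. In the undirected case, a line of work begun by Kelner & Mądry (2009) led to the exact sampler of Schild (2018), with cost $m^{1+o(1)}$ times a factor depending on the weight ratio. Anari et al. (2021b) gave an approximate sampler with nearly linear cost. Anari et al. (2021a) sampled directed trees in parallel and noted that no almost linear sequential algorithm was known. For unweighted Eulerian graphs, Anari (2026) obtained approximate samples in time $m^{3/2}$ and Gao (2026) in time $m$, both up to logarithmic factors.

We show that (1) can be sampled exactly in nearly linear time, with no condition on the graph or the weights. There are three steps. Sections 2.2 and 2.3 give a sampler whose cost depends only on the logarithm of the hitting time. Section 2.4 computes arbitrarily small hitting probabilities to high relative accuracy. Section 2.5 uses these probabilities to fast-forward through many bottlenecks at once, which removes the hitting time from the bound. Proofs are in the Appendix.

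## 2. Method

### 2.1. Background and main result

We reverse the edges in (1), so that each non-root node chooses a parent. A *network* has a set $V$ of $n$ nodes, a root $r\notin V$, and $m$ edges with positive weights $w_e$. Each edge has its tail in $V$ and its head in $V\cup\{r\}$. Loops and parallel edges are allowed. The root must be reachable from every node, so $m\ge n$.

A *tree* is a choice of one outgoing edge at each node of $V$ that forms no cycle. Its weight is $w(T)=\prod_{e\in T}w_e$. A *random tree* has law $w(T)/Z$, where $Z=\sum_Tw(T)$.

We charge one operation for real arithmetic, a square root, a comparison, or a uniform draw from $[0,1]$. Rounding is carried out by comparisons. We write $\operatorname{polylog}(x)$ for a quantity bounded by a constant times a fixed power of $\log(2x)$.

**Theorem 1.** *There is an algorithm that, given any network with $m$ edges, returns an exact random tree in an expected $m\operatorname{polylog}(m)$ operations.*

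*Remark 1.* Order $m$ operations are necessary in general, since an unread edge may be heavy enough to belong to nearly every tree.

We use the following standard facts. Let $L$ be the Laplacian indexed by $V$: the diagonal matrix of total outgoing weights minus the matrix of edge weights. The matrix-tree theorem (Tutte, 1948) states that $Z=\det L$; both sides vanish if the root is not reachable.

Rescaling all edges out of one node does not change the law of the tree. Normalizing in this way gives a random walk, whose transition matrix on $V$ we denote by $P$. The row sums of $G=(I-P)^{-1}$ are the expected times to reach $r$, and their maximum is the *hitting time*. The entry $G_{uv}$ is the total weight of walks from $u$ to $v$. Considering the walks that pass through $v$ gives

$$
G_{uv}G_{vz}\le G_{vv}G_{uz}. \tag{2}
$$

Bounding a determinant by the product of the $\ell_1$ norms of its rows gives

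$$
|\det(I+X)|\le\exp\Big(\sum_{u,v}|X_{uv}|\Big). \tag{3}
$$

Call a nonnegative $n\times n$ matrix $P$ *$\kappa$-transient* if $P$ or $P^{\mathsf T}$ has row sums at most one and every entry of $G=\sum_{j\ge0}P^j$ is at most $\kappa$. Transposes and principal submatrices inherit this property, and (2) holds for all such matrices.

**Lemma 1** (Cohen et al., 2016, Theorem 42, with the solver of Cohen et al., 2018, Corollary 1.2). *Let $P$ be $\kappa$-transient with at most $m$ nonzero entries, where $m\ge n$. Given $b$ and $\epsilon\in(0,1/2)$, a vector $x$ with $\|(I-P)x-b\|_2\le\epsilon\|b\|_2$ can be computed in an expected $m\operatorname{polylog}(m\kappa/\epsilon)$ operations.*

The cited results cover row or column diagonally dominant matrices. Their cost is polylogarithmic in the condition numbers of the matrix and its diagonal, which here are polynomial in $n\kappa$. They succeed with high probability, and we check the residual and repeat if necessary, so the stated guarantee always holds.

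We also use dynamic trees (Sleator & Tarjan, 1983). In a rooted forest, these allow us to delete an edge, attach a root to another component, or find the root above a node, each in $O(\log n)$ amortized operations.

### 2.2. Sampling signs by solving an equation

Let $f(x)$ be the distance from $x$ to the nearest even integer, applied coordinatewise to vectors. Away from the integers its slope is $1$ or $-1$.

**Theorem 2.** *Let $K$ be a real $n\times n$ matrix with $\|K\|_2\le1/2$, and let $\xi$ be uniform on $[0,2)^n$. The equation $x+Kf(x)=\xi$ has a unique solution, and its vector of slopes satisfies*

$$
\Pr\{f'(x)=\sigma\}=2^{-n}\det(I+K\operatorname{diag}\sigma),\qquad\sigma\in\{-1,1\}^n. \tag{4}
$$

*Suppose that for every $j\ge0$ and $y\in[0,1]^n$, the product $Ky$ can be computed with Euclidean error at most $2^{-j}$ in an expected $\tau(j+1)^c$ operations, where $\tau\ge n$ and $c$ is constant. Then (4) can be sampled exactly in an expected $\tau\operatorname{polylog}(n)$ operations.*

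*Remark 2.* The proof cuts a torus into cells whose volumes are determinants. An et al. (2014) used a decomposition of this kind, with cells indexed by undirected spanning trees, to prove the matrix-tree theorem. Here the cell containing a given point can be found by a contraction, and no symmetry of $K$ is needed.

### 2.3. Sampling trees by repeated halving

**Theorem 3.** *Given a network and an upper bound $\kappa$ on its hitting time, an exact random tree can be drawn in an expected $m\operatorname{polylog}(m\kappa)$ operations.*

Call a network *dyadic of depth $k$* if every weight lies in $\{1,1/2,\ldots,2^{-k}\}$ and, at each node of $V$, the outgoing weights sum to one and the incoming weights sum to at most one. Rescaling and rounding will reduce Theorem 3 to a dyadic network $\mathcal N$ of depth $O\{\log(2m\kappa)\}$. We now lower the depth without adding edges.

An edge $v\to u$ of weight one belongs to every tree. We contract it by deleting $v$ and redirecting the edges entering $v$ to $u$. The network stays dyadic, because if $u\ne r$ then $v\to u$ was the only edge entering $u$.

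Suppose now that all weights are at most $1/2$. Divide the edges leaving each node $v$ into sets $O_v^1,O_v^2$ of weight exactly $1/2$. Divide the edges entering $v$ into sets $I_v^1,I_v^2$ of weight at most $1/2$. Both divisions are possible, because the partial sums of these weights, taken in decreasing order, cannot jump over $1/2$.

For $s\in\{-1,1\}^V$, form $\mathcal N_s$ as follows.

- Replace each $v$ by two copies $v^1,v^2$, and let $v^a$ receive the edges $I_v^a$.
- If $s_v=1$, the edges $O_v^1$ leave $v^1$ and the edges $O_v^2$ leave $v^2$. If $s_v=-1$, exchange the two sets.
- Double every weight.

Let $Z(s)$ be the total weight of the trees of $\mathcal N_s$. Whenever $Z(s)>0$, $\mathcal N_s$ is a dyadic network of depth $k-1$ with the same number of edges as $\mathcal N$.

**Lemma 2.** *The numbers $p(s)=2^{-n}Z(s)/Z$ sum to one. If $s$ is drawn from $p$, then a random tree of $\mathcal N_s$ can be converted into a random tree of $\mathcal N$ in $O\{n\log(2n)\}$ operations.*

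**Lemma 3.** *If $\mathcal N$ has $N$ edges, an exact draw from $p$ takes an expected $N\operatorname{polylog}(2^kN)$ operations.*

**Algorithm 1.** The halving sampler for a dyadic network.

1. Contract all edges of weight one. If no node remains, return these edges.
2. Draw $s$ from $p$ by Lemma 3.
3. Apply the algorithm to $\mathcal N_s$.
4. Convert the resulting tree by Lemma 2, and restore the contracted edges.

*Remark 3.* Pairing incoming with outgoing edges underlies the correspondence between trees and Eulerian tours (van Aardenne-Ehrenfest & de Bruijn, 1951), and the switching networks of Anari (2026). Our switches move half of a node's weight at once. To prove Lemma 3 we reveal $s$ gradually, as in a localization scheme (Chen & Eldan, 2022), and draw each increment by Theorem 2.

### 2.4. Computing small probabilities

The additive error in Lemma 1 hides the small probabilities that determine how a walk crosses a bottleneck. The next result has no dependence on how small they are.

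**Theorem 4.** *Let $P$ be as in Lemma 1. Given a nonnegative row vector $b$ and $\epsilon\in(0,1/2)$, a vector $x$ satisfying $(1-\epsilon)bG\le x\le bG$ in every coordinate can be computed in an expected $m\operatorname{polylog}(m\kappa/\epsilon)$ operations.*

By transposition the same holds for $Gb$. The proof uses an ordered list of overlapping clusters. Let $\operatorname{vol}(U)$ be $|U|$ plus the number of nonzero entries in the rows of $P$ indexed by $U$. A walk is *covered* by a list $C_1,\ldots,C_\ell$ of node sets if its successive nodes can be assigned nondecreasing indices of sets that contain them.

**Lemma 4.** *In an expected $m\operatorname{polylog}(m\kappa)$ operations, one can compute a list of nonempty sets $C_1,\ldots,C_\ell$ of total volume $O\{m\log(2m)\}$, and a number $\lambda>0$ with $\log(1/\lambda)\le\operatorname{polylog}(m\kappa)$, such that:*

1. *$G_{uv}\ge\lambda$ whenever $u$ and $v$ lie in a common set;*
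2. *the uncovered walks have total weight at most $1/4$.*

*Remark 4.* Solving for the large coordinates first is the threshold decay method of Ghadiri, Nguyen & Yang (2025). Farfan, Ghadiri & Yang (2025) combined it with low-diameter covers to obtain almost linear time for symmetric systems. Lemma 4 adapts the directed decomposition of Bernstein, Nanongkai & Wulff-Nilsen (2022) to walk weights. It borrows a binary search from Ashvinkumar et al. (2024), and overlapping clusters from Haeupler, Jiang & Saranurak (2025).

### 2.5. Removing all bottlenecks

We first record a squeeze argument (Devroye, 1986) that restores exactness after weights have been approximated.

**Lemma 5.** *Let two networks have the same edges, at most $m$ in number, with weights satisfying $(1-\epsilon)w_e\le\hat w_e\le w_e$, where $\epsilon\le(2m)^{-4}$. Suppose that $\hat w$ is known and that $w$ can be computed in $O(m^3)$ operations. Then a random tree for $w$ can be obtained from an expected number at most $1+m^{-3}$ of random trees for $\hat w$, with an expected $O(m)$ further operations.*

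This lets us handle a single trap of arbitrary depth.

**Lemma 6.** *Given a node $c$ and a bound $\kappa\ge1$ on the expected time to reach $\{c,r\}$ from every node, an exact random tree can be drawn in an expected $m\operatorname{polylog}(m\kappa)$ operations.*

For the general case we maintain a set $R$ of *anchors*, such that the walk reaches $R\cup\{r\}$ quickly. The anchors receive disjoint *basins* $D_c$. We replace the edges out of each anchor $c$ by the distribution of the first node visited outside $D_c$. This is the fast-forwarding step of Tam et al. (2024), applied to the network itself. It does not change the law of the tree edges leaving nodes outside $D_c$, and it allows a constant fraction of the anchors to be dropped.

**Algorithm 2.** The sampler for an arbitrary network.

1. Start with $R=V$.
2. While $R$ is nonempty, compute the basins, fast-forward every anchor using Theorem 4, and drop at least one eighth of the anchors.
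3. Draw a tree of the final network by Theorem 3.
4. Undo the rounds in reverse order. In each round, apply Lemma 5, then restore the anchors one at a time, redrawing the edges out of each basin by Lemma 6.

The proof of Theorem 1 specifies these steps. The round structure resembles the parallel algorithm of Lovász (1985) for minimum-weight branchings.

### 2.6. Sampling the root, and other consequences

**Corollary 1.** *For a directed graph with $m$ edges, each of the following can be sampled exactly in an expected $m\operatorname{polylog}(m)$ operations:*

1. *the joint distribution (1), for any nonnegative weights giving it positive total mass;*
2. *the invariant distribution of an irreducible Markov chain whose positive transitions are the edges of the graph;*
3. *a uniformly random Eulerian tour, if the graph is Eulerian.*

The first statement covers both the circulation case and the general case of Tam et al. (2024). Symmetric weights give an exact nearly linear sampler for undirected spanning trees.

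## 3. Discussion

Theorem 1 shows that bottlenecks have no effect on the worst-case cost of exact tree sampling beyond logarithmic factors. On a complete graph, a full conditional update of the tree costs about as much as evaluating the $n^2$ kernel values.

The theorem counts exact arithmetic operations, as does the solver of Cohen et al. (2018), and we have not analysed bit complexity. The power of the logarithm is large and has not been optimized. We report no experiments and claim no practical advantage over the fast-forwarded algorithm at moderate sizes. Algorithm 1 needs only a solver for sparse diagonally dominant systems and dynamic trees, so it is the natural starting point for an implementation.

## Appendix: Proofs

### Proof of Theorem 2

The map $x\mapsto\xi-Kf(x)$ contracts Euclidean distances by a factor of at least two. Hence $\Phi(x)=x+Kf(x)$ is a bijection of $\mathbb R^n$. It commutes with translations by $2\mathbb Z^n$, so it induces a bijection of the torus $\mathbb R^n/2\mathbb Z^n$.

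The torus consists of $2^n$ unit cubes, one for each slope vector $\sigma$. On each cube $\Phi$ is affine with determinant $\det(I+K\operatorname{diag}\sigma)$, which is positive because $\|K\|_2<1$. By a change of variables, $x$ modulo $2$ has constant density $2^{-n}\det(I+K\operatorname{diag}\sigma)$ on that cube. This proves (4), and shows that the fractional parts of $x$ are uniform.

Set $x^{(0)}=\xi$ and $x^{(j+1)}=\xi-Kf(x^{(j)})$, computing the product with error at most $2^{-j}$. By induction,

$$
\|x^{(j)}-x\|_2\le e_j:=(\sqrt n+2j)2^{-j}.
$$

Stop once every coordinate of $x^{(j)}$ is farther than $e_j$ from the integers. Then $f'(x^{(j)})=f'(x)$. Failure to stop by step $j$ requires a coordinate of $x$ within $2e_j$ of an integer, which has probability at most $4ne_j$. The expected cost is therefore of order $\sum_j\tau(j+1)^c\min(1,4ne_j)$, as claimed. ∎

### Proof of Lemma 2

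We merge the two copies of one node $v$ at a time. Fix the edges chosen at all other nodes, and assume they form no cycle. They then form a forest with roots $r,v^1,v^2$. Give each edge leaving $v$ the type $0$, $1$ or $2$, according to whether its head lies in the component of $r$, $v^1$ or $v^2$.

After merging, an edge out of $v$ completes a tree exactly when it has type $0$. Before merging, we choose an edge $e_1$ out of $v^1$ and an edge $e_2$ out of $v^2$. These come from opposite sets $O_v^a$, and the ordered pair determines $s_v$. The pair completes a tree exactly when its types are $(0,0)$, $(0,1)$ or $(2,0)$.

Keep $e_1$ if it has type $0$, and keep $e_2$ otherwise. A given edge $e$ of type $0$ is kept for the pairs $(e,e')$ with $e'$ of type $0$ or $1$, and for the pairs $(e',e)$ with $e'$ of type $2$. Thus each $e'$ in the set opposite to $e$ occurs exactly once. Including a factor $1/2$ for the sign, these pairs have total weight

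$$
\tfrac12\cdot2w_e\sum_{e'}2w_{e'}=w_e .
$$

Repeating over all nodes maps the measure with mass $2^{-n}w(T')$ on pairs $(s,T')$ to the measure $w(T)$ on trees of $\mathcal N$. This gives both distributional claims.

To implement a merge, cut $e_1$ and $e_2$ in a dynamic tree and find the type of $e_1$. Then relink the kept edge and attach the other copy of $v$ below its tail. ∎

### Proof of Lemma 3

*Interpolation.* Let $A$ be the transition matrix of $\mathcal N_s$ at $s=(1,\ldots,1)$. Its order is $2n\le N$. Its row and column sums are at most one, so $\|A\|_2\le1$.

Let $Y$ have columns $(e_{v^1}-e_{v^2})/\sqrt2$, where here $e$ denotes a coordinate vector. For $\theta\in[-1,1]^V$, put

$$
M_\theta=I-YY^{\mathsf T}+Y\operatorname{diag}(\theta)Y^{\mathsf T},\qquad L_\theta=I-M_\theta A,\qquad Z(\theta)=\det L_\theta .
$$

The matrix $M_\theta$ has $2\times2$ blocks with diagonal entries $(1+\theta_v)/2$ and off-diagonal entries $(1-\theta_v)/2$. Hence $M_sA$ is the transition matrix of $\mathcal N_s$, and the two definitions of $Z(s)$ agree.

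Changing $\theta_v$ is a rank-one update, so $Z(\theta)$ is affine in each coordinate. Therefore $Z(0)=Z$ by Lemma 2, and $Z(\theta)>0$ in the open cube. Moreover,

$$
p_\theta(s)=\frac{Z(s)}{Z(\theta)}\prod_v\frac{1+\theta_vs_v}{2}
$$

is a probability distribution for $\theta$ in the open cube.

We need a bound on $L_\theta^{-1}$. Suppose $Z(\theta)>0$ and every edge of the corresponding network has weight at least $\beta$. Let $z$ be column $v$ of $L_\theta^{-1}$, with $z_r=0$. Incoming weights sum to at most one, so

$$
z_v=z^{\mathsf T}L_\theta z\ge\tfrac12\sum_ew_e\big(z_{\mathrm{tail}(e)}-z_{\mathrm{head}(e)}\big)^2\ge\frac{\beta}{2N}\max_uz_u^2 .
$$

The last step applies the Cauchy–Schwarz inequality along a path to the root. Thus every entry of $L_\theta^{-1}$ is at most $2N/\beta$.

*One step.* Start at $\theta=0$. From the current $\theta$, put $\delta_v=(1-|\theta_v|)/2$ and $\Delta=\operatorname{diag}(\delta)$. Move to $\theta+\Delta\sigma$, where $\sigma\in\{-1,1\}^V$ has probability

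$$
2^{-n}\frac{Z(\theta+\Delta\sigma)}{Z(\theta)}=2^{-n}\det(I+K\operatorname{diag}\sigma),\qquad K=-\Delta^{1/2}Y^{\mathsf T}AL_\theta^{-1}Y\Delta^{1/2}.
$$

We claim that $\|K\|_2\le1/2$. Given $g$, let $z=L_\theta^{-1}Y\Delta^{1/2}g$, $y=Az$ and $a=Y^{\mathsf T}y$. Then $z=M_\theta y+Y\Delta^{1/2}g$, so $z$ and $y$ have the same component orthogonal to the columns of $Y$. Since $\|y\|_2\le\|z\|_2$,

$$
\sum_va_v^2\le\sum_v(\theta_va_v+\delta_v^{1/2}g_v)^2\le\sum_v\Big(|\theta_v|a_v^2+\frac{\delta_vg_v^2}{1-|\theta_v|}\Big),
$$

where the second inequality is convexity of the square. Rearranging gives $\|Kg\|_2^2=\sum_v\delta_va_v^2\le\|g\|_2^2/4$.

After $t$ steps we have $1-|\theta_v|\ge2^{-t}$, so $M_\theta A$ is $(2^{k+t+1}N)$-transient. By Lemma 1 and Theorem 2, the next step can be drawn exactly in an expected $N\operatorname{polylog}(2^{k+t}N)$ operations.

*Many steps.* Run $t$ steps, ending at $\theta$, and then draw $s$ from $p_\theta$. The probabilities telescope. A given path together with $s$ has probability

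$$
2^{-nt}\,p(s)\prod_v(1+\theta_vs_v). \tag{5}
$$

Write $E_0$ for expectation when all the signs $\sigma_v$ are fair and independent. Under $E_0$, the coordinates of $\theta$ are independent with mean zero. Summing (5) over paths therefore shows that $s$ has law $p$. It also shows that

$$
E(1-\theta_vs_v)=E_0(1-\theta_v^2)\le2E_0(1-|\theta_v|)^{1/2}\le2(0.97)^t. \tag{6}
$$

For the last inequality, a fair step multiplies $1-|\theta_v|$ by $1/2$ or by at most $3/2$, with equal probabilities, and $\{(1/2)^{1/2}+(3/2)^{1/2}\}/2<0.97$.

*The final draw.* It remains to draw from $p_\theta$ quickly. Let $s^*$ be the vector of signs of $\theta$, with ties broken arbitrarily. Put $\kappa_*=2^{k+1}N^2$ and $\eta=1/(3N^4\kappa_*)$. Call $\theta$ *good* if $\sum_v(1-|\theta_v|)\le\eta$ and $Z(s^*)>0$. The second condition is checked by testing reachability of the root.

If $\sum_v(1-\theta_vs_v)\le\eta$, then $s=s^*$ and $\theta$ is good. By (6) and Markov's inequality, a choice $t=O(k+\log N)$ makes $\theta$ good with probability at least $1-N^{-4}$.

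For good $\theta$, the row sums of $L_{s^*}^{-1}$ are at most $\kappa_*$, and the absolute entries of $M_\theta-M_{s^*}$ sum to at most $2\eta$. By (3), $Z(\theta)/Z(s^*)\le\exp(2\eta\kappa_*)$. Consequently

$$
p_\theta(s^*)\ge(1-\eta/2)\exp(-2\eta\kappa_*)\ge1-N^{-4}.
$$

Sample $p_\theta$ by inversion, using one uniform variable $U$ and a lexicographic order that puts $s^*$ first. If $\theta$ is good and $U\le1-N^{-4}$, the answer is $s^*$. Otherwise, find the answer one coordinate at a time. The probability of a prefix $s_1,\ldots,s_j$ is

$$
\frac{Z(s_1,\ldots,s_j,\theta_{j+1},\ldots,\theta_n)}{Z(\theta)}\prod_{v\le j}\frac{1+\theta_vs_v}{2},
$$

so this costs $O(N^4)$ operations. It occurs with probability at most $2N^{-4}$. ∎

### Proof of Theorem 3

Use Lemma 1 to find a row vector $x$ such that all coordinates of $x(I-P)$ lie in $[1/2,3/2]$. Then $1/2\le x_v\le2n\kappa$. Rescale the edges out of each $v$ to have total weight $x_v$. The incoming weight at $v$ is now at most $x_v-1/2$, and the inverse Laplacian has row sums at most $2\kappa$.

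Let $\eta$ be the largest power of two not exceeding $1/(8m\kappa)$. Round each weight $w_e$ up to a multiple $\bar w_e$ of $\eta$. The incoming weight at each node is still at most its outgoing weight.

The absolute entries of the change in the Laplacian sum to at most $2m\eta$. By (3), the total tree weight grows by a factor of at most $\exp(4m\eta\kappa)\le e^{1/2}$. Draw a tree for $\bar w$ and accept it with probability $\prod_{e\in T}w_e/\bar w_e$. This gives the law for $w$ after a constant expected number of trials.

To draw a tree for $\bar w$, add loops so that all outgoing weights equal a common power of two of size $O(n\kappa)$, and divide by that number. Replace each edge by parallel edges according to the binary expansion of its weight. The result is dyadic of depth $k=O\{\log(2m\kappa)\}$, with $O(mk)$ edges. Algorithm 1 halts after at most $k$ halvings, and Lemmas 2 and 3 give its correctness and cost. ∎

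### Proof of Lemma 4

Let $\Lambda$ be a sufficiently large fixed power of $2m\kappa$, and put

$$
h=\log_2(4m),\qquad p=\frac1{200h},\qquad\Gamma=\lceil p^{-1}\log(10n)\rceil,\qquad t_0=\tfrac12\Lambda^{-\Gamma}.
$$

We construct a list $\mathcal C(U)$ recursively for node sets $U$, starting with all nodes. The list is empty when $U$ is empty. Write $H=(I-P_{UU})^{-1}$, so that $H_{uv}\le G_{uv}$. Every solve below costs $\operatorname{vol}(U)\operatorname{polylog}(m\kappa)$ by Lemma 1.

*Pairs.* Given $x=aH$ with $a\ge0$, and a threshold $t$, compute $\hat x$ with error at most $t/(2\Lambda)$ in each coordinate. Define

$$
B=\{v:\hat x_v\ge t\},\qquad B^+=\{v:\hat x_v\ge t/\Lambda\}.
$$

For $u\in B$ and $v\in U\setminus B^+$, inequality (2) gives $H_{uv}\le\kappa x_v/x_u\le3\kappa/\Lambda$. Call a walk in $U$ from $B$ to $U\setminus B^+$ an *escape*. The escapes of a pair have total weight at most $3n^2\kappa/\Lambda$. For pairs built from a column vector $Ha$, escapes run in the opposite direction and the same bound holds.

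*A trial.* Sample $O(h)$ nodes $z$ of $U$ independently, with probability proportional to volume. Compute their rows and columns of $H$ with error at most $t_0/2$. Let $\alpha_v$ be the fraction of the sample for which the computed $H_{vz}$ is at least $t_0$. Define $\alpha'_v$ likewise from $H_{zv}$.

By Hoeffding's inequality, with probability at least $0.9$ the following bounds hold for every $v$, together with their analogues for $\alpha_v'$:

$$
\frac{\operatorname{vol}\{z:H_{vz}\ge t_0/2\}}{\operatorname{vol}(U)}\ge\alpha_v-0.1,\qquad
\frac{\operatorname{vol}\{z:H_{vz}\ge2t_0\}}{\operatorname{vol}(U)}\le\alpha_v+0.1. \tag{7}
$$

*Case 1: some node $c$ has $\alpha_c,\alpha_c'\ge0.6$.* With threshold $t_0/4$, build a pair $(B_1,B_1^+)$ from row $c$ of $H$ and a pair $(B_2,B_2^+)$ from column $c$. Accept the trial if $B_1$ and $B_2$ each have at least half the volume of $U$, as they do under (7). Output

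$$
\mathcal C(U\setminus B_1),\quad B_1^+\cap B_2^+,\quad\mathcal C(U\setminus B_2).
$$

For $u,v$ in the middle set, both $H_{uc}$ and $H_{cv}$ are at least $t_0/(8\Lambda)$. By (2), $G_{uv}\ge\lambda:=t_0^2/(64\Lambda^2\kappa)$.

A walk in $U$ that contains no escape stays in $B_1^+$ from its first visit to $B_1$, and stays in $B_2^+$ until its last visit to $B_2$. It therefore splits into three consecutive, possibly empty, pieces lying in $U\setminus B_1$, $B_1^+\cap B_2^+$ and $U\setminus B_2$.

*Case 2: there is no such node.* Then either the nodes with $\alpha_v<0.6$ or those with $\alpha'_v<0.6$ have at least half the volume. We treat the first possibility. For the second, use columns in place of rows and reverse the order of the two sublists below.

List these nodes as $v_1,\ldots,v_k$. Draw independent integers $\gamma_i\ge0$ with $\Pr(\gamma_i\ge j)=(1-p)^j$. Reject the trial if some $\gamma_i$ exceeds $\Gamma$, which has probability at most $0.1$.

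Let $(B_j,B_j^+)$ be the pair with threshold $1/2$ built from $\sum_{i\le j}\Lambda^{\gamma_i}H_{v_i,\cdot}$. Take $B_0$ to be empty, and note that $B_k$ contains every $v_i$. Binary search finds $j$ with

$$
\operatorname{vol}(B_{j-1})<0.1\operatorname{vol}(U)\le\operatorname{vol}(B_j).
$$

Accept the trial if $\operatorname{vol}(B_j^+)\le0.9\operatorname{vol}(U)$ and $\operatorname{vol}(B_j^+\setminus B_j)\le\operatorname{vol}(U)/(10h)$. Output $\mathcal C(U\setminus B_j)$ followed by $\mathcal C(B_j^+)$. A walk in $U$ with no escape splits into two consecutive pieces lying in these sets.

To bound the acceptance probability, let $i(v)$ be the first $i$ with $\Lambda^{\gamma_i}H_{v_iv}\ge\Lambda^{-2}$, or infinity if there is none. Call $v$ *ambiguous* if $i(v)$ is finite and that product is less than one. By memorylessness, this has probability at most $1-(1-p)^2\le2p$. By Markov's inequality, the ambiguous nodes have volume at most $\operatorname{vol}(U)/(10h)$ with probability at least $0.9$.

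Now let $v$ be unambiguous. Since $\Lambda\ge4n$, it lies outside $B_j^+$ for $j<i(v)$, and it lies in $B_j$ for $j\ge i(v)$. Hence $B_j^+\setminus B_j$ contains only ambiguous nodes. Also, an unambiguous $v\in B_j^+\setminus B_{j-1}$ has $i(v)=j$, so $H_{v_jv}\ge\Lambda^{-\Gamma}=2t_0$. Under (7), it follows that $\operatorname{vol}(B_j^+)\le(0.1+0.7+0.1)\operatorname{vol}(U)$.

Thus a trial is accepted with probability at least $0.7$. We repeat until one is accepted.

*Accounting.* Each child has at most $0.9$ of its parent's volume, so the recursion has depth at most $7h$. The children's volumes sum to at most $1+1/(10h)$ times the parent's. Every level therefore has volume $O(m)$. This bounds the running time, the total volume of the list, and the number of pairs used.

By induction, every uncovered walk contains an escape of one of these $O(mh)$ pairs. The portions before and after an escape each contribute a factor of at most $n\kappa$. The uncovered walks thus have total weight $O(mh\,n^4\kappa^3/\Lambda)$, which is at most $1/4$ by the choice of $\Lambda$. ∎

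### Proof of Theorem 4

Take the list from Lemma 4 and put $x^*=bG$. We maintain an estimate $x$, a residual $\rho$ and a discarded mass $\tau$. All three are nonnegative row vectors, and

$$
x+(\rho+\tau)G=x^*.
$$

Initially $\rho=b$ and $x=\tau=0$. The vector $\rho G$ will never increase in any coordinate.

*Sweeps.* Let $S=\|\rho\|_1$ at the start of a sweep, and put $\zeta=1/(4\ell n^2\kappa)$. Call $v$ *large* if $\rho_v\ge\zeta S$. A sweep considers $C_1,\ldots,C_\ell$ in order, and *pushes* each set that contains a large node when its turn comes.

To push $C$, put $\eta=\zeta S/(4n\kappa)$. Solve $\tilde y(I-P_{CC})=\rho_C-\eta\mathbf 1$ with residual at most $\eta$ in each coordinate. Lemma 1 applies at the required precision, because $\|\rho\|_1\le n\kappa S$ throughout the sweep. Let $y=\max(\tilde y,0)$, extended by zero outside $C$. Add $y$ to $x$ and subtract $y(I-P)$ from $\rho$.

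Taking the positive part preserves the inequality $\tilde y(I-P_{CC})\le\rho_C$, so $\rho$ stays nonnegative. With $y^*=\rho_C(I-P_{CC})^{-1}$, we have $0\le y^*-y\le2\eta n\kappa$ on $C$. The new residual on $C$ equals $(y^*-y)(I-P_{CC})$, so its coordinates are at most $\zeta S/2$. Thus, pushed or not, $C$ contains no large node just after its turn.

Let $\phi_i(v)$ be the total weight of walks from $v$ that are not covered by $C_i,\ldots,C_\ell$. Then $\phi_1\le1/4$, $\phi_{\ell+1}\ge1$, and every $\phi_i\le n\kappa$. Conditioning on the first step shows that $\phi_i=P\phi_i$ on $C_i$, while $\phi_i=\phi_{i+1}$ outside $C_i$.

Pushing $C_i$ therefore leaves the scalar $\rho\phi_i$ unchanged. After its turn, replacing $\phi_i$ by $\phi_{i+1}$ adds at most $n^2\kappa\zeta S$. Discarding mass can only decrease these quantities. At the end of the sweep,

$$
\|\rho\|_1\le S/4+\ell n^2\kappa\zeta S=S/2.
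$$

*Retirement.* Choose the least integer $J$ with $2^J\ge n\kappa^2/(\epsilon\lambda\zeta)$. At the end of the $J$th sweep after a set is first pushed, retire all its nodes. Any residual at a retired node, then or later, is moved immediately to $\tau$.

Suppose $v$ retires because of a set first pushed in a sweep with initial mass $S$. That set contained a large node, so $x_v^*\ge\lambda\zeta S$. At retirement, $(\rho G)_v\le\kappa2^{-J}S$. Discarding an amount at $v$ reduces $(\rho G)_v$ by at least that amount. Hence, at all times,

$$
\tau_v\le\kappa2^{-J}S\le\frac{\epsilon x_v^*}{n\kappa}.
$$

By (2), $x_v^*G_{vz}\le\kappa x_z^*$, and therefore $\tau G\le\epsilon x^*$.

*Termination and cost.* Every node belongs to some set, since a walk of length zero has weight one and must be covered. While $\rho\ne0$, each sweep starts with a large node and so performs a push. Each set is pushed at most $J+1$ times. The process therefore ends with $\rho=0$, and then $(1-\epsilon)x^*\le x\le x^*$.

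To skip inactive sets, keep the nodes in a priority queue by residual. Keep the large nodes in a second queue, ordered by the next set containing them. A push of $C$ changes at most $\operatorname{vol}(C)$ residuals. Each node that is large at the start of a sweep belongs to a set pushed in that sweep, so all queue operations can be charged to pushes. The total cost is $m\operatorname{polylog}(m\kappa/\epsilon)$. ∎

### Proof of Lemma 5

Draw a tree for $\hat w$, and accept it with probability $\prod_{e\in T}\{(1-\epsilon)w_e/\hat w_e\}$. An accepted tree has the law for $w$. The acceptance probability lies in $[1-n\epsilon,1]$, which bounds the expected number of trials.

The exact weights are needed only when the uniform variable used in the test exceeds $1-n\epsilon$. Computing them contributes $O(n\epsilon m^3)=O(1)$ expected operations. ∎

### Proof of Lemma 6

Let $h_u$ be the probability of reaching $r$ before $c$ from $u$, with $h_r=1$ and $h_c=0$. Form an auxiliary network on $c$ and the nodes with $h_u>0$. Multiply each transition probability by the value of $h$ at its head, and delete edges of weight zero.

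We claim that the tree path from $c$ to $r$ has the same law in both networks. In the original network, a path $\gamma$ has probability proportional to its weight times the principal minor of $I-P$ on the nodes off $\gamma$. In the auxiliary network, the transition probabilities out of $u\ne c$ are $P_{uv}h_v/h_u$. The weight of $\gamma$ therefore changes by a constant factor, and the minor on nodes with $h_u>0$ is unchanged by diagonal similarity.

The nodes other than $c$ with $h_u=0$ lie on no path $\gamma$, and have no edges to nodes with $h_u>0$. They contribute a constant factor to the original minor. This proves the claim.

Let $G'$ be the inverse of $I-P$ restricted to $V\setminus\{c\}$. In the auxiliary walk, the expected number of visits to $v$ from $u\ne c$ is $G'_{uv}h_v/h_u$. By (2), this is at most $G'_{vv}\le\kappa$. The auxiliary hitting time is thus at most $n\kappa$.

Compute $h$ by Theorem 4 with $\epsilon=(2m)^{-4}/\kappa$. Let $t$ be the vector of expected hitting times in the exact auxiliary network, and let $\hat P$ be the transition matrix for the approximate weights. Then

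$$
\hat Pt\le\frac{t-\mathbf 1}{1-\epsilon}\le t-\tfrac12\mathbf 1,
$$

so the approximate network has hitting time at most $2n\kappa$.

Theorem 3 and Lemma 5 now give an exact tree of the auxiliary network. Keep only its path from $c$. Conditional on this path, the rest of the original tree is a random tree of the network in which the path is merged with the root. That network has hitting time at most $\kappa$, so Theorem 3 completes the draw. ∎

### Proof of Theorem 1

Put

$$
J=\lceil\log_{8/7}n\rceil+1,\qquad b=\lceil\log_2(n+1)\rceil,\qquad\beta_j=\tfrac14\{b(3n+5)\}^{j-J}.
$$

Label the nodes and the root by distinct binary strings of length $b$. We construct networks $\mathcal N_j$ on $V$, decreasing anchor sets $R_j$, and bounds $\kappa_j$ on the expected time to reach $R_j\cup\{r\}$ in $\mathcal N_j$. Start with the given network, $R_0=V$ and $\kappa_0=1$. In describing round $j<J$, we write $R=R_j$ and $\beta=\beta_j$, and $P$ refers to $\mathcal N_j$.

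*Step 1: basins.* Let $g(u)\in[0,1]^b$ be the expected label of the first element of $R\cup\{r\}$ visited from $u$, counting time zero. For $c\in R$, put

$$
\psi_c(u)=\|g(u)-\operatorname{label}(c)\|_1.
$$

This is the expected Hamming distance between the label reached and that of $c$. It is harmonic outside $R\cup\{r\}$, vanishes at $c$, and is at least one on the rest of $R\cup\{r\}$.

Using $b$ solves from Lemma 1, compute every $g(u)$ with $\ell_1$ error at most $\beta$. For each $u\in V$, find the $\ell_1$ distance from the computed vector to the nearest binary string. One of the intervals $[3i\beta,3(i+1)\beta)$, with $1\le i\le n+1$, contains none of these $n$ distances. Set

$$
\vartheta_j=(3i+1)\beta,\qquad D_c=\{u\in V:\psi_c(u)<\vartheta_j\}.
$$

We have $\vartheta_j+\beta\le(3n+5)\beta\le1/4$. The basins are therefore disjoint, and $c$ is the only anchor in $D_c$. They can be identified from the computed distances and the rounded vectors. The empty interval guarantees that

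$$
\psi_c(u)\ge\vartheta_j+\beta\qquad(u\notin D_c). \tag{8}
$$

The following properties hold.

- **(a)** From $u\in D_c$, the walk reaches $c$ before leaving $D_c$ with probability at least $\beta/(\vartheta_j+\beta)\ge1/(3n+5)$. This follows from (8) by optional stopping.
- **(b)** From $u\notin D_c$, the first element of $R\cup\{r\}$ visited differs from $c$ with probability at least $\beta/b$.
- **(c)** From $u\in D_c$, that element equals $c$ with probability at least $1-\vartheta_j$.

Properties (b) and (c) hold because distinct labels have Hamming distance between $1$ and $b$.

*Step 2: fast-forwarding.* For each anchor $c$, let $F=D_c\setminus\{c\}$ and $x=P_{cF}(I-P_{FF})^{-1}$. Replace the edges out of $c$ by one edge to each $y\notin D_c$, including the root, with weight

$$
P_{cy}+\sum_{u\in F}x_uP_{uy}, \tag{9}
$$

omitting zero weights. Here $P_{ur}$ denotes the transition probability to the root. In the Laplacian $I-P$, this replacement adds $x_u$ times row $u$ to row $c$, for every $u\in F$. It therefore preserves the determinant.

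Call the resulting network $\mathcal N_j'$. Let $\mathcal N_{j+1}$ be obtained in the same way, but with $x$ computed by Theorem 4 to relative accuracy $\{2(J+1)m\}^{-4}$. The matrices $P_{FF}$ are $\kappa_j$-transient and the basins are disjoint, so one round has nearly linear cost in the current number of edges.

*Step 3: dropping anchors.* In $\mathcal N_{j+1}$, a walk from $c$ leaves $D_c$ at its first step. The transitions from non-anchors are unchanged. By (b), the next element of $R\cup\{r\}$ that it visits differs from $c$ with probability at least $\beta/b$.

Choose a uniformly random subset $A$ of $R$. Let $a_c$ be the probability that this next element lies in $A\cup\{r\}$. One solve gives all the $a_c$ with error at most $\beta/(8b)$. Drop each $c\notin A$ whose computed value is at least $\beta/(4b)$.

Given $c\notin A$, the symmetry between $A$ and its complement in $R\setminus\{c\}$ shows that $a_c\ge\beta/(2b)$ with probability at least $1/2$. Each anchor is thus dropped with probability at least $1/4$. It follows that at least one eighth of them are dropped with probability at least $1/7$. Redraw $A$ until this happens, and let $R_{j+1}$ be the remaining anchors.

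Every dropped anchor has $a_c\ge\beta/(8b)$, and $A\subseteq R_{j+1}$. We may therefore take

$$
\kappa_{j+1}=\kappa_j+8b(1+\kappa_j)/\beta_j.
$$

After at most $J$ rounds no anchor remains. Throughout, $\log\kappa_j=O\{\log^3(2n)\}$.

*Step 4: the number of edges.* We first show that the basins are nested. Suppose $u$ had basin $D$ in round $i<j$, and that $u\in D_c$ in round $j$. Between these rounds, only edges out of $R_i$ have changed. Hence (c) for round $i$ still holds in $\mathcal N_j$. Since $R_j\subseteq R_i$, the strong Markov property gives, for every $v\in D$,

$$
\psi_c(v)\le\psi_c(u)+b\vartheta_i<\vartheta_j+\beta_j.
$$

By (8), $v\in D_c$. Thus $D\subseteq D_c$.

It follows by induction that every head of an edge out of a modified node is, in the original network, the head of an edge out of that node's most recent basin. The basins in one round are disjoint, so each round creates at most $m$ edges. All the networks therefore have at most $(J+1)m$ edges. Constructing them takes an expected $m\operatorname{polylog}(m)$ operations.

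*Step 5: undoing a round.* Theorem 3 samples the final network in an expected $m\operatorname{polylog}(m)$ operations. Suppose we can sample $\mathcal N_{j+1}$. The exact weights (9) can be found by Gaussian elimination, so Lemma 5 gives a random tree $T$ of $\mathcal N_j'$. We now restore the anchors' edges from $\mathcal N_j$, one anchor at a time.

Consider the networks just before and after restoring $c$. Fix one outgoing edge at every node outside $D_c$. The total weight of the trees extending this choice is the determinant of the Laplacian in which those nodes retain only their chosen edges. The two such Laplacians differ by the row operation of Step 2, which involves only rows in $D_c$. Their determinants are equal.

The edges of $T$ leaving nodes outside $D_c$ therefore already have the correct joint law. It suffices to redraw the edges out of $D_c$ from their conditional law in the restored network.

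This conditional law is that of a random tree in a network on $D_c$. Its edges are those of $\mathcal N_j$, except that each head outside $D_c$ is replaced by the first element of $D_c\cup\{r\}$ on its path in $T$. A dynamic tree finds these new heads after the edges out of $D_c$ have been cut.

In this smaller network, divide the walk into attempts. An attempt ends on reaching $c$ or on using an edge that originally left $D_c$. Each attempt has expected length at most $\kappa_j$, and by (a) it reaches $c$ with probability at least $1/(3n+5)$. The expected time to reach $\{c,r\}$ is thus at most $(3n+5)\kappa_j$, whatever the outside edges are.

Lemma 6 performs the redraw at a cost of $\operatorname{polylog}(m)$ per edge out of $D_c$. Summing over the disjoint basins, we obtain an exact random tree of $\mathcal N_j$.

Finally, let $E_j$ be the expected cost of sampling $\mathcal N_j$. We have shown that

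$$
E_j\le(1+m^{-3})E_{j+1}+m\operatorname{polylog}(m).
$$

There are $O\{\log(2m)\}$ rounds, so $E_0\le m\operatorname{polylog}(m)$. ∎

### Proof of Corollary 1

Reverse the edges, and scale the weights so that all positive $q_{j,l}$ and $g_r$ lie in $[a,1]$ for some $a>0$. Add a new root, joined from each $v$ with $g_v>0$ by an edge of weight $\epsilon g_v$, where $\epsilon=\{a/(m+n)\}^n$.

Trees with exactly one new edge have total weight at least $\epsilon a^n$. The other trees have total weight at most $\epsilon^2(m+n)^n=\epsilon a^n$. Apply Theorem 1 until a tree has exactly one new edge, and delete that edge. This takes at most two trials in expectation and gives the law (1).

For the second statement, take $g\equiv1$ and $q_{j,l}=P_{lj}$. By the Markov chain tree theorem, the root has the invariant distribution.

For the third, fix the first edge of the tour, and draw a uniform tree directed towards its tail. Order the outgoing edges at each node uniformly at random, subject to the fixed edge coming first at the root and the tree edge coming last at every other node. Following these orders gives a uniform tour, by the bijection of van Aardenne-Ehrenfest & de Bruijn (1951). ∎
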